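# The depinning transition of half-space last passage percolation with an arbitrary wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** The phase diagram of half-space models in the Kardar–Parisi–Zhang (KPZ) class has been computed for special boundary weights, for which the model is a degeneration of a half-space Macdonald process. We study exponential last passage percolation next to a wall with an arbitrary i.i.d. law having an exponential moment. No closeness to a solvable law is assumed. We prove that the depinning transition is always of finite order: the excess free energy lies between two powers of the distance to the critical point. At the critical point the fluctuations have order $n^{1/3}$, but no limit law is the GSE Tracy–Widom law or a Gaussian law. We also prove the scaling relations between free energy, correlation length and variance. We do not identify the critical exponent or the critical law.

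## 1. Introduction

Kardar [Kar85] predicted that a directed polymer in a random half-plane unbinds from an attractive wall at a critical value of the attraction, where its excess free energy vanishes quadratically. Baik and Rains [BR01] found the fluctuations in solvable models. They are GSE Tracy–Widom in the unbound phase, GOE Tracy–Widom at the critical point, and Gaussian in the bound phase. Barraquand, Borodin and Corwin [BBC20] introduced half-space Macdonald processes in order to obtain this picture at positive temperature. Much has been proved since.

- **One-point laws.** The transition is established for exponential last passage percolation [BBCS18], the log-gamma polymer and the KPZ equation [IMS22], and ASEP and the stochastic six-vertex model [He23].
- **Full scaling limit.** The half-space directed landscape is constructed in [DZ26], and polynuclear growth converges to it [Che26].
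- **Bound phase.** Path localization is proved for the log-gamma polymer in [DZh24]. Gaussian fluctuations are proved for general weights in [Gin24].

The results that reach the critical point use a boundary law matched to the bulk by a Littlewood identity. The prediction is that this matching is irrelevant. For a general wall, however, there is no formula for the critical point or for a stationary measure. Two neighbouring problems show that the order of the transition is a real question. An attractive line in the full plane produces a transition of infinite order [BSS14, SSZ24]. A strongly disordered wall without bulk disorder is also expected to do so [DR14]. We prove that this never happens for a wall with light tails next to an exponential bulk.

### 1.1. The model

The sites are the points $(x,t)\in\mathbb Z_{\ge0}\times\mathbb Z$ with $x+t$ odd, and a path makes steps $(\pm1,1)$. The weights are independent:
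$$\omega_{x,t}=E_{x,t}-2\quad(x\ge1),\qquad \omega_{0,t}=\eta_t+h .$$
Here the $E_{x,t}$ are exponential with mean one and $h\in\mathbb R$. The $\eta_t$ are i.i.d. with $\mathbb Ee^{c|\eta|}<\infty$ for some $c>0$. This is last passage percolation in a half-quadrant, rotated and centered.

The weight $w(\pi)$ of a path is the sum over its sites other than the first. Let $G(p,q)$ be the largest weight of a path from $p$ to $q$. Let $D(p,q)$ be the same quantity for paths that avoid the wall $\{x=0\}$. Endpoints of time intervals are always even. We write
$$G(s,t)=G((1,s),(1,t)),\qquad G_n=G(0,n),$$
and similarly for $D$. Let $N_n$ be the number of visits to the wall of the geodesic for $G_n$.

The model $D$ is solvable, and $D_n/(2n^{1/3})$ converges to the GSE law [BBCS18, Theorem 1.4]. By superadditivity, $\mathbb ED_n\le0$ and
$$F(h)=\lim_{n}\frac{\mathbb EG_n}{n}=\sup_n\frac{\mathbb EG_n}{n}\ge0 .$$
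The function $F$ is convex and nondecreasing. Define the *critical point* and the *correlation length* by
$$h_c=\sup\{h:F(h)=0\},\qquad \xi(h)=\min\{n\ge2:\ \mathbb EG_n\ge n^{1/3}\}.$$
Thus $\xi=\infty$ exactly when $F=0$.

### 1.2. Main results

All constants may depend on the law of $\eta$.

**Theorem A.** *The critical point is finite. There are $\beta<\infty$ and $c,C>0$ such that*
$$c\,(h-h_c)^{\beta}\le F(h)\le C\,(h-h_c)^{4/3},\qquad h_c\le h\le h_c+1 .$$

**Theorem B.** *Let $h=h_c$.*

1. *The variables $G_n/n^{1/3}$ have bounded moments of every order, and their variances are bounded below.*
2. *For large $n$ we have $\mathbb E[G_n-D_n]\ge cn^{1/3}$. Every limit law of $G_n/(2n^{1/3})$ stochastically dominates the GSE law, has a strictly larger mean, and is not Gaussian.*
3. *There is $a>0$ such that $n^{1/3+a}\le\mathbb EN_n\le Cn^{5/6}$ for large $n$.*

**Theorem C.** *Uniformly in $h\le h_c+1$ and $n\ge2$,*
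$$F\asymp\xi^{-2/3},\qquad \operatorname{Var}G_n\asymp n^{2/3}+n\sqrt F .$$

Every wall therefore has a third, critical regime, distinct from the GSE and Gaussian ones. These results fall short of full universality. That would say that $F\asymp(h-h_c)^2$ and that the critical law is GOE, and we prove neither statement. Our $\beta$ is not explicit, and we treat only zero temperature.

### 1.3. Ideas of the proof and relation to earlier work

The main point is the exponent $a>0$ in Theorem B. Since $\frac{d}{dh}\mathbb EG_n=\mathbb EN_n$, it forces $\xi$ to be polynomial in $1/(h-h_c)$. The proof has three steps.

- **A closed wall is rarely approached.** Moving the wall backwards is the same as moving the endpoints, which changes the mean passage time only slightly. This bounds the expected number of near-contacts.
- **The critical wall is visible at every scale.** If the wall contributes little at one scale, the first step shows that it contributes little at all larger scales. Then $h<h_c$.
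- **One exponent is known for every wall.** Open the wall one site at a time, in increasing order of time. The gains add up to order $n^{1/3}$. So a site is visited with probability $n^{-2/3}$, up to logarithms, when the wall is closed after it. We reopen the later part of the wall one scale at a time, and show that most scales multiply this probability by a constant larger than one.

Several ideas come from elsewhere. Local modifications of a geodesic at many scales were used by Basu, Sidoravicius and Sly [BSS14]. Translating the boundary of a half-plane appears in Wehr and Woo [WW98]. The finite-size correlation length and the scaling relations follow the pattern of Kesten [Kes87]. The exponent $2/3$ in the third step plays the role of the five-arm exponent of percolation [KSZ98]. The upper bound in Theorem A is an argument of the type in [CCFS86].

### 1.4. Outline of the paper

Section 2 collects the basic estimates. Section 3 proves the scaling relations and the upper bounds. Sections 4, 5 and 6 carry out the three steps above. Section 7 deduces the theorems.

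## 2. Preliminaries

Fix $h_0$ with $F(h_0-1)>0$. Throughout, $h\in[-\infty,h_0]$, and constants are uniform in $h$. The value $h=-\infty$ means $G=D$ and $\xi=\infty$. We fix
$$\varepsilon=10^{-4},\qquad \Lambda=2^{30}.$$

### 2.1. Planarity

A *pattern* is a set of times at which the wall is open to paths. For each pattern, geodesics are almost surely unique. If $\pi,\pi'$ are paths over the same times, then so are $\pi\wedge\pi'$ and $\pi\vee\pi'$, and
$$w(\pi\wedge\pi')+w(\pi\vee\pi')=w(\pi)+w(\pi').\tag{2.1}$$
For an interval $I=[s,t]$ put $g(I)=G(s,t)-D(s,t)\ge0$, and write $g_n=g([0,n])$.

**Lemma 2.1.** *(a) A geodesic moves weakly to the left if its endpoints move to the left or its pattern is enlarged.*

*(b) Any path crossing $I$ can be changed inside $I$ so that it avoids the wall there, at a cost of at most $g(I)$.*

*Proof.* For (a), apply (2.1) to the two geodesics and use uniqueness. For (b), let $\pi$ be the part of the path in $I$ and let $\pi'$ be the geodesic for $D(s,t)$. The path $\pi\vee\pi'$ has the endpoints of $\pi$ and avoids the wall. Also $w(\pi\wedge\pi')\le G(s,t)$. Now use (2.1). ∎

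### 2.2. Bulk estimates

Let $f_0(x,t)=\sqrt{t^2-x^2}-t$. We use the following estimate for the centered exponential passage time $L$ in the whole plane [BGZ21, Theorems 4.1 and 4.2].

Fix $\psi<1$. Let $U$ be a parallelogram with two sides at constant times. Suppose it has large duration $d$, width of order $d^{2/3}$, and slope at most $\psi$ in absolute value. Write $L^U$ for the passage time inside $U$. Then, with probability at least $1-Ce^{-cy}$, all $p$ in the first third of $U$ and all $q$ in the last third satisfy
$$f_0(q-p)-yd^{1/3}\le L^U(p,q)\le L(p,q)\le f_0(q-p)+yd^{1/3}.\tag{2.2}$$

Let $\varphi(v)=\sqrt{1-v^2}-1$ for $|v|\le3/4$, continued by its tangent lines, and put $f(x,t)=t\varphi(x/t)$. Then $f$ is concave, superadditive and nondecreasing in $t$. We have $f\le-x^2/(2t)$ for $|x|\le t$, and $f\ge-x^2/t$ for $|x|\le 3t/4$.

Cut a path at sites $z_i=(x_i,t_i)$, $0\le i\le r$, and suppose that the slope $v$ of $z_r-z_0$ satisfies $|v|\le0.6$. Strict concavity and Cauchy–Schwarz give, for all $i<j$,
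$$Q:=f(z_r-z_0)-\sum_lf(z_{l+1}-z_l)\ \ge\ c\,\frac{(x_j-x_i-v(t_j-t_i))^2}{t_j-t_i}.\tag{2.3}$$

**Definition 2.2.** For an interval $I$ of length $\tau$, put
$$e_I(p,q)=\tau^{1/3}\big(1+(x_p+x_q)\tau^{-2/3}\big)^{\varepsilon}.$$
Let $Y(I)$ be the least $y\ge1$ such that the following hold for all sites $p,q$ off the wall, with times in $I$, that are joined by a path:
$$G(p,q)\le f(q-p)+y\,e_I(p,q),\tag{U}$$
$$D(p,q)\ge f(q-p)-y\,e_I(p,q)\quad\text{if }|x_q-x_p|\le\tfrac23(t_q-t_p).\tag{L}$$
Write $Y^0(I)$ for this variable when $h=-\infty$.

The variables attached to intervals with disjoint interiors are independent.

**Lemma 2.3.** *We have $\mathbb P(Y^0(I)>y)\le Ce^{-y^c}$.*

*Proof.* For each dyadic $d\le2\tau$, fix a net of parallelograms of duration of order $d$. Choose it so that any pair of sites with duration in $[d,2d]$ and slope at most $7/8$ lies in the first and last thirds of one of them. The pairs with $x_p+x_q\le j\tau^{2/3}$ need at most $C(j\tau/d)^C$ parallelograms. By a union bound, outside an event of probability $Ce^{-y^c}$, the error in (2.2) is at most $y(d/\tau)^{1/10}e_I(p,q)$ for all these pairs. Bounded durations are handled by the tails of single weights. This gives (U) for slopes up to $7/8$.

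For steeper pairs, $f_0$ lies below $f$ by a fixed fraction of the duration. Enlarge the short side of the lattice rectangle from $p$ to $q$ by a small fraction of the duration. Then (2.2) and a union bound over pairs give (U).

For (L), join $p$ to $q$ through points at dyadic time distances $d\ge d_0$ from the nearer endpoint. Place each point $C_0d^{2/3}$ to the right of the straight segment. For large $C_0$, the parallelogram used for each step stays off the wall during that step. The two end steps cost a constant, since bulk weights are at least $-2$. By Taylor's formula the sum of $f$ over the steps is at least $f(q-p)-C\tau^{1/3}$. The errors form a geometric series. ∎

**Lemma 2.4.** *For every $y$ there are $W,p_0>0$ with the following property. For all large even $\varrho$, with probability at least $p_0$, some path from $(1,0)$ to $(1,\varrho)$ inside $1\le x\le W\varrho^{2/3}$ has weight at least $y\varrho^{1/3}$.*

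*Proof.* The GSE law is unbounded above, so $\mathbb P(D_\varrho\ge y\varrho^{1/3})\ge2p_0$ for some $p_0>0$. By (U) and Lemma 2.3, the geodesic leaves this region with probability at most $p_0$ if $W$ is large. ∎

### 2.3. Estimates below the correlation length

**Lemma 2.5.** *If $|I|\le2\xi$, then $\mathbb P(Y(I)>y)\le Ce^{-y^c}$.*

*Proof.* Let $I=[0,\tau]$ and $V=\max_{0\le s\le t\le\tau}G(s,t)\ge0$. Cut a path at its visits to the column $x=1$ just before its first wall visit and just after its last one. Superadditivity of $f$ gives $Y(I)\le CY^0(I)+V\tau^{-1/3}$. It remains to bound $V$.

A path between sites of column 1 splits into excursions into the bulk and single wall visits. Let $b$ be the largest weight of such a piece in $I$. Then $\mathbb P(b>k\tau^{1/3})\le Ce^{-k^c}$.

First let $\tau<\xi$. By superadditivity and (L), $V\le G_\tau+CY^0(I)\tau^{1/3}$. Hence $\mathbb EV\le C\tau^{1/3}$, and $\mathbb P(V>u)\le1/2$ for some $u\le C\tau^{1/3}$.

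If $V>k(u+b)$, there are $k$ successive intervals $[s,t]\subset I$ with $G(s,t)>u$. The first time at which such an interval is completed is a stopping time, and later weights are independent of it. So this event has probability at most $2^{-k}$. Thus $\mathbb P(V>Ck^2\tau^{1/3})\le Ce^{-k^c}$.

For $\xi\le\tau\le2\xi$, split $I$ into a bounded number of intervals that are shorter than $\xi$ or have length 2. Each cut adds at most $b$ to $V$. ∎

### 2.4. Regular scales

Let $\ell\ge2\Lambda$. Put $\tau_k=2\Lambda^k$ for $0\le k\le m$, where $m$ is maximal with $\Lambda\tau_m\le\ell$, and put $\tau_{m+1}=\ell$. Define the slabs $S_{-1}=[0,2]$ and $S_k=[\tau_k,\tau_{k+1}]$, and set $Y_k=Y(S_k)$.

**Definition 2.6.** Scale $k$ is *$M$-regular* if $Y_i\le M2^{|i-k|}$ for all $i$.

**Lemma 2.7.** *Let $\gamma$ be the geodesic from $(1,0)$ to $(1,\ell)$ for any pattern. Then*
$$X_k:=\gamma(\tau_k)\tau_k^{-2/3}\le C\max_i2^{-|i-k|}Y_i .$$

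*Proof.* We claim that for $1\le k\le m$,
$$X_k\le\tfrac1{10}(X_{k-1}+X_{k+1})+C(Y_{k-1}+Y_k).\tag{2.4}$$
If $\gamma(\tau_{k+1})\ge\tau_{k+1}/8$, then $X_k\le2\tau_k^{1/3}\le16\Lambda^{-1/3}X_{k+1}$, which suffices.

Otherwise the chord of $\gamma$ between times $\tau_{k-1}$ and $\tau_{k+1}$ has slope at most $1/4$. Let $\bar X\tau_k^{2/3}$ be its position at time $\tau_k$. Then $\bar X\le\Lambda^{-2/3}X_{k-1}+\Lambda^{-1/3}X_{k+1}$. Bound the weight of $\gamma$ in the two slabs from above by (U). Bound it from below by (L), using a lattice point next to the chord. By (2.3),
$$(X_k-\bar X)^2\le C(Y_{k-1}+Y_k)(1+X_{k-1}+X_k+X_{k+1})^\varepsilon .$$
Young's inequality gives (2.4).

Now fix $k$ and take $j$ maximizing $2^{-|j-k|}X_j$. If $j$ is $0$ or $m+1$, then $X_j\le3$. Otherwise $X_{j\pm1}\le2X_j$, and (2.4) gives $X_j\le C(Y_{j-1}+Y_j)$. ∎

**Lemma 2.8.** *Let the pairs $(Y_i,\mathcal H_i)$ be independent, where the $Y_i$ have the tails of Lemma 2.5 and the $\mathcal H_i$ are events. For each $b>0$ there are $M$ and $p>0$ with the following property. Suppose that $\mathbb P(\mathcal H_i^c)\le p$ for all $i$. Then, among any $r$ consecutive scales, at least $r/2$ are $M$-regular and satisfy $\mathcal H_i$, with probability at least $1-e^{-br}$.*

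*Proof.* Let $d_i$ be the distance from $i$ to the given set of scales. The number of these scales spoiled by index $i$ is at most
$$n_i=\big(2\log_2(Y_i/M)+1\big)\mathbf 1_{Y_i>M2^{d_i}}+\mathbf 1_{d_i=0}\mathbf 1_{\mathcal H_i^c}.$$
For large $M$ and small $p$ we have $\mathbb Ee^{2(b+1)n_i}\le1+2^{-d_i}/4$. The product over $i$ is at most $e^r$. Apply Markov's inequality. ∎

**Lemma 2.9.** *Let $d\le s$ and $s+d\le\xi$. For $1\le y\le d^{1/10}$,*
$$\mathbb P\big(G(0,s+d)-G(0,s)>yd^{1/3}\big)\le Ce^{-y^c}.$$
*The same holds with time reversed. Moreover,*
$$\mathbb ED_{s+d}-\mathbb ED_s\le Cd^{1/3}+Cs^{1/3}e^{-d^c}.\tag{2.5}$$

*Proof.* We may assume that $y$, and hence $d$, is large. If $s\le\Lambda^4d$, use $Y([0,s+d])$.

Otherwise apply Lemma 2.7 backwards from $(1,s+d)$, at a scale with $2d\le\tau_k<2\Lambda d$. Outside an event of probability $Ce^{-y^c}$, both $X_k$ and $Y([s+d-\tau_k,s+d])$ are at most $y^{1/4}$. Redirect the geodesic at time $s+d-\tau_k$ towards $(1,s)$. By (U) and (L) this costs at most $Cy^{1/2}d^{1/3}$.

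For (2.5), take $h=-\infty$ and integrate the tail. Beyond $y=d^{1/10}$, use Cauchy–Schwarz and Lemma 2.3. ∎

## 3. Scaling relations

**Lemma 3.1.** *Suppose $\xi<\infty$. For $0\le u\le n$, the variable $\Delta=G(0,n)-G(0,u)-G(u,n)\ge0$ satisfies $\mathbb E\Delta^2\le C\xi^{2/3}$.*

*Proof.* Let $s\le u\le s'$ be the visits of the geodesic to column 1 that are nearest to $u$. Either $s=s'$ and $\Delta=0$, or
$$\Delta\le D(s,s')-G(s,u)-G(u,s').$$
Let $i=\lfloor(u-s)/\xi\rfloor$ and $j=\lfloor(s'-u)/\xi\rfloor$. By superadditivity, $G(s,u)+G(u,s')$ is at least a sum of $i+j$ independent copies of $G_\xi$ plus two remainders controlled by (L). Each copy has mean at least $\xi^{1/3}$. Bound $D(s,s')$ by (U).

This gives $\Delta\xi^{-1/3}\le\max_{i,j\ge0}(Z_{i,j}-i-j)$. By Lemmas 2.3 and 2.5, $\|Z_{i,j}\|_{10}\le C(1+i+j)^{1/2}$. Hence $\sum_{i,j}\mathbb E(Z_{i,j}-i-j)_+^2\le C$. ∎

**Proposition 3.2.** *We have $F\asymp\xi^{-2/3}$ and $\operatorname{Var}G_n\asymp n^{2/3}+n\sqrt F$.*

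*Proof.* Let $\xi<\infty$. Superadditivity gives $F\ge\xi^{-2/3}$. Lemma 3.1 gives $\mathbb EG_{k\xi}\le k(\mathbb EG_\xi+C\xi^{1/3})$, so $F\le C\xi^{-2/3}$.

For $n\le\xi$, Lemma 2.5 gives $\mathbb EG_n^2\le Cn^{2/3}$. By Lemma 2.4, for each $y$ we have $\mathbb P(G_n\ge yn^{1/3})\ge c(y)>0$. For bounded $n$ this holds because the weights are unbounded. Hence $\operatorname{Var}G_n\asymp n^{2/3}$.

For $n>\xi$, split $[0,n]$ into blocks with lengths in $[\xi,2\xi]$. For any block $[u,u']$, Lemma 3.1 gives
$$G_n=G(0,u)+G(u,u')+G(u',n)+\Delta',\qquad \Delta'\ge0,\quad\|\Delta'\|_2\le C\xi^{1/3}.$$
Resampling one block therefore changes $G_n$ by $O(\xi^{1/3})$ in $L^2$. The Efron–Stein inequality gives $\operatorname{Var}G_n\le Cn\xi^{-1/3}$.

Conversely,
$$\mathbb E[G_n\mid\text{block}]-\mathbb EG_n\ge G(u,u')-C\xi^{1/3}.$$
The right side exceeds $\xi^{1/3}$ with probability at least $c$. The left sides are orthogonal for different blocks, so $\operatorname{Var}G_n\ge cn\xi^{-1/3}$. ∎

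**Proposition 3.3.** *For $n\le\xi$ we have $\mathbb EN_n\le Cn^{5/6}$.*

*Proof.* Each wall visit is followed by a visit to column 1. Let $I_t$ be the indicator that the geodesic visits $(1,t)$. It is the derivative of $G_n$ in $E_{1,t}$, and it is nondecreasing in $E_{1,t}$. Integration by parts for the exponential law gives
$$\operatorname{Cov}(G_n,E_{1,t})=\mathbb E[E_{1,t}I_t]\ge\mathbb EI_t .$$
Sum over $t$ and use Cauchy–Schwarz to get $\mathbb EN_n\le(n\operatorname{Var}G_n)^{1/2}$. ∎

## 4. A closed wall is rarely approached

In this section $K$ is a large integer, $\sigma\ge\sigma_0(K)$ is even, $n=K\sigma$, and $I_i=[i\sigma,(i+1)\sigma]$. Define
$$\widetilde D_i=\max_x\big[D((1,0),(x,i\sigma))+D((x,(i+1)\sigma),(1,n))\big],$$
$$\mathcal N_i=\big\{\widetilde D_i-D(0,i\sigma)-D((i+1)\sigma,n)\le K^{1/100}\sigma^{1/3}\big\}.$$
The event $\mathcal N_i$ does not depend on the weights in $I_i$.

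**Proposition 4.1.** *We have $\sum_{i=2}^{K-3}\mathbb P(\mathcal N_i)\le K^{1/4}$.*

*Proof.* Put $n'=n-\sigma$. Deleting the block $I_i$ shows that $\mathcal N_i$ has the same probability as
$$\mathcal N_i'=\big\{D(0,n')-D(0,i\sigma)-D(i\sigma,n')\le K^{1/100}\sigma^{1/3}\big\}.$$
Let $H=\lceil K^{1/12}\rceil\sigma$. We discard the $O(K^{1/12})$ indices with $n'-i\sigma<\Lambda^2H$.

*A local gain.* Put fresh bulk weights on the sites with $x\le0$. Let $R=W'H^{2/3}$, rounded to an even integer, for a large constant $W'$. Let $\Gamma_i\ge0$ be the increase of $D(0,n')$ when paths may use $x\ge1-R$ during $(i\sigma,i\sigma+H)$.

Apply Section 2.4, with $h=-\infty$, to the geodesic from $(1,i\sigma)$ to $(1,n')$. At least $c\log K$ scales satisfy $K^{1/25}\sigma\le\tau_j<\tau_{j+1}\le H$. By Lemma 2.8 there is an absolute constant $M$ such that one of them is $M$-regular with probability at least $1-K^{-2}$.

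Let $\ell$ be the length of the corresponding slab. The geodesic enters and leaves it within distance $CM\ell^{2/3}$ of the wall, and it collects at most $C_M\ell^{1/3}$ there. Replace this part by a path that goes to column 1 in the first third of the slab, spends the middle third in $x\le0$, and then returns. By (L), the first and last thirds cost at most $C_M\ell^{1/3}$.

Apply the mirror image of Lemma 2.4 to the fresh weights in $x\le-1$. With conditional probability at least $c$, the replacement gains
$$2\ell^{1/3}\ge K^{1/100}\sigma^{1/3}+\sigma^{1/3}.$$
The new path is admissible if $W'$ is large. Hence
$$\mathbb E\Gamma_i\ge c\,\sigma^{1/3}\big(\mathbb P(\mathcal N_i')-K^{-2}\big).\tag{4.1}$$

*The total gain.* Let $D^{(R)}$ be the value of $D(0,n')$ when $x\ge1-R$ is allowed at all times. Suppose two paths use the added strip on disjoint sets of times. Their maximum does not use it at all. So (2.1) and induction give
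$$\sum_i\Gamma_i\le D^{(R)}-D(0,n')$$
for any family of indices with disjoint windows $(i\sigma,i\sigma+H)$.

By translation, $D^{(R)}$ has the law of $D((1+R,0),(1+R,n'))$. Join these two points to column 1 in time $H$ each. By superadditivity, (L) and (2.5),
$$\mathbb ED^{(R)}\le\mathbb ED_{n'+2H}+CH^{1/3}\le\mathbb ED_{n'}+C'H^{1/3}.$$
The indices split into $\lceil K^{1/12}\rceil$ families with disjoint windows. With (4.1) we get $\sum_i\mathbb P(\mathcal N_i)\le CK^{1/12+1/36}\le K^{1/4}$. ∎

**Lemma 4.2.** *Let $n=K\sigma\le\xi$. Outside an event of probability $K^{-50}$, the following holds for all $2\le i\le K-3$. If the geodesic for $G_n$ visits $\{x\le\sigma^{2/3}\}$ during $I_i$, and $\sum_{j\ne i}g(I_j)\le\sigma^{1/3}$, then $\mathcal N_i$ occurs.*

*Proof.* Put $u=K^{1/200}\sigma^{1/3}$. Let $z$ be a site of the geodesic during $I_i$ with $1\le x_z\le\sigma^{2/3}$. By superadditivity,
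$$G((1,0),z)\le G(0,(i+2)\sigma)-D(z,(1,(i+2)\sigma)).$$
By (L) and Lemma 2.9, the right side is at most $G(0,i\sigma)+u$ outside an event of probability $K^{-60}$. Argue in the same way after $z$, and apply Lemma 2.1(b). This gives
$$G_n\le D(0,i\sigma)+D((i+1)\sigma,n)+\sum_{j\ne i}g(I_j)+2u .$$

On the other hand, let $x_*$ be the maximizer in $\widetilde D_i$. It is independent of the weights in $I_i$. The passage time across $I_i$ from position $x_*$ to position $x_*$, restricted to $x\ge x_*$, has the law of $D_\sigma$. So $G_n\ge\widetilde D_i-u$ outside an event of probability $K^{-60}$. Combine the two bounds. ∎

## 5. The critical wall is visible at every scale

**Proposition 5.1.** *The critical point is finite. There are $\theta>0$ and $n_0$ such that*
$$\mathbb Eg_n\ge\theta n^{1/3}\qquad\text{whenever }h_c\le h\le h_0\text{ and }n_0\le n\le\xi .$$

*Proof.* Take $K$ large, $\theta=K^{-3}$ and $n_0=\sigma_0(K)$.

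*One step.* Suppose that $\sigma\ge n_0$, $n=K\sigma\le\xi$ and $\mathbb Eg_\sigma\le\theta\sigma^{1/3}$. By Lemma 2.1(b), $g_n$ is at most the sum of $g(I_i)$ over the blocks in which the geodesic visits the wall.

The variable $g(I_i)$ is independent of $\mathcal N_i$ and of the other $g(I_j)$. By Markov's inequality,
$$\mathbb P\Big(\sum_{j\neq i}g(I_j)>\sigma^{1/3}\Big)\le K\theta .$$
Use Lemma 4.2 and Proposition 4.1. On the exceptional event, use Cauchy–Schwarz and Lemma 2.5. We obtain
$$\mathbb Eg_n\le\theta\sigma^{1/3}\big(5+K^{1/4}+K^2\theta\big)+CK^{-25}n^{1/3}\le\theta n^{1/3}.$$

*Iteration.* Suppose that $\mathbb Eg_\sigma<\theta\sigma^{1/3}$ for some $n_0\le\sigma\le\xi$. We claim that $\xi=\infty$.

If not, iteration gives $\sigma'\in(\xi/K,\xi]$ with $\mathbb Eg_{\sigma'}\le\theta\sigma'^{1/3}$. Take a multiple $n'$ of $\sigma'$ in $[C_0\xi,(C_0+1)\xi]$. For a large absolute constant $C_0$, superadditivity and (L) give $\mathbb EG_{n'}\ge\xi^{1/3}$. Since $\mathbb ED_{n'}\le0$,
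$$\xi^{1/3}\le\mathbb Eg_{n'}\le\frac{n'}{\sigma'}\,\theta\sigma'^{1/3}\le CK^{2/3}\theta\,\xi^{1/3}.$$
This is false for large $K$. So $\xi=\infty$ and $F(h)=0$.

In particular $\mathbb EG_r\le0$ for all $r$. Expectations at a fixed size are continuous in $h$. Hence both $\sigma\le\xi$ and $\mathbb Eg_\sigma<\theta\sigma^{1/3}$ persist when $h$ is slightly increased. Therefore $h<h_c$.

Finally, as $h\to-\infty$, we have $\mathbb Eg_r\to0$ for each $r\le n_0$. The hypothesis then holds with $\sigma=n_0$, so $h_c>-\infty$. ∎

## 6. Counting contacts

**Proposition 6.1.** *There are $a>0$ and $n_1$ such that $\mathbb EN_n\ge n^{1/3+a}$ whenever $h_c\le h\le h_0$ and $n_1\le n\le\xi$.*

### 6.1. Reopening the wall

For odd $t\in(0,n)$, let $A^t$ be the event that the geodesic from $(1,0)$ to $(1,n)$ visits $(0,t)$ when the wall is open exactly up to time $t$.

Open the wall sites in increasing order. The gain at $t$ is at most $(\eta_t+h+2)_+\mathbf 1_{A^t}$. The expected gains sum to $\mathbb Eg_n\ge\theta n^{1/3}$. By Lemmas 2.1(b) and 2.5, the times within $\alpha n$ of either end contribute at most $C(\alpha n)^{1/3}$. Fix a small $\alpha>0$ and truncate $\eta$ at $C\log n$. Then
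$$\sum_{\alpha n\le t\le(1-\alpha)n}\mathbb P(A^t)\ge\frac{cn^{1/3}}{\log n}.\tag{6.1}$$

Fix such a $t$, and shift time so that $t=-1$. A path through $(0,-1)$ also passes through $(1,0)$. Define slabs $S_k^+$ forwards from time $0$, and $S_k^-$ backwards from time $0$, as in Section 2.4. Let $Y_k$ be the larger of the two slab variables, or the only one if just one exists. Regularity now refers to these $Y_k$.

Let $m$ be the largest index with $\Lambda\tau_{m+1}\le\alpha n/2$, where $\tau_k=2\Lambda^k$. Then $m\ge\log n/\log\Lambda-C$.

Let $A_k$ be the event that the geodesic visits $(0,-1)$ when the wall is closed during $(0,\tau_k)$ and open at all other times. By Lemma 2.1(a),
$$A^t\subset A_{m+1}\subset\dots\subset A_0\subset\{\text{the geodesic for the open wall visits }(0,-1)\}.$$

**Lemma 6.2.** *Let $p>0$, and let $K$ be a large enough power of $2^{10}$. There are constants $k_0$ and $C_K$ such that the following holds for $k_0\le k\le m$.*

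*There is an event $\mathcal H_k$, depending only on the weights in $S_k^+$, with $\mathbb P(\mathcal H_k^c)\le p$. On an enlarged space there are at most $C_K$ random environments. Each agrees with $\omega$ outside $S_k^+$, and each has law at most $C_K\mathbb P$.*

*If $\omega\in A_{k+1}\cap\mathcal H_k$ and scale $k$ is $K^\varepsilon$-regular, then with conditional probability at least $1/2$ one of these environments lies in $A_k\setminus A_{k+1}$ and has $Y_k\le C_K$.*

*Proof of Proposition 6.1.* Take $M$ and $p$ from Lemma 2.8 with $b=4\log\Lambda$. Take $K$ in Lemma 6.2 with $K^\varepsilon\ge M$. Call $j\ge k_0$ *good* if it is $K^\varepsilon$-regular and $\mathcal H_j$ holds. Let $R_k$ be the number of good $j<k$. For $\lambda\in(1,2]$ put
$$Z_k=\mathbb E[\mathbf 1_{A_k}\lambda^{R_k}].$$
Then
$$Z_k-Z_{k+1}=\mathbb E[\mathbf 1_{A_k\setminus A_{k+1}}\lambda^{R_k}]-(\lambda-1)\,\mathbb E[\mathbf 1_{A_{k+1}}\mathbf 1_{k\text{ good}}\lambda^{R_k}].$$

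Choose $L$ with $K^\varepsilon2^L\ge C_K$. A good index $j\le k-L$ stays good in the environment supplied by Lemma 6.2, so $R_k$ decreases by at most $L$. Summing over the possible environments gives
$$\tfrac12\,\mathbb E[\mathbf 1_{A_{k+1}}\mathbf 1_{k\text{ good}}\lambda^{R_k}]\le2^LC_K^2\,\mathbb E[\mathbf 1_{A_k\setminus A_{k+1}}\lambda^{R_k}].$$
With $\lambda=1+2^{-L-1}C_K^{-2}$ we obtain $Z_k\ge Z_{k+1}$.

For large $n$, Lemma 2.8 gives $R_{m+1}\ge(m-k_0)/2$ outside an event of probability $n^{-2}$. Hence the geodesic for the open wall visits our site with probability at least
$$Z_{k_0}\ge Z_{m+1}\ge\lambda^{(m-k_0)/2}\big(\mathbb P(A^t)-n^{-2}\big).$$
The prefactor is at least a positive power of $n$. Sum over $t$ and use (6.1). ∎

### 6.2. Proof of Lemma 6.2

We insert two rewards next to the wall, just before and just after a block in which the wall gives a definite gain. We then tune a third reward, placed in the bulk. It is chosen to win when the wall is closed in that block and to lose when it is open.

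Put $T=\tau_k$. We measure time in units of $T$, position in units of $T^{2/3}$, and weight in units of $T^{1/3}$. Thus $S_k^+=[1,\Lambda]$. The notation $\mathsf 1$ stands for the lattice column $x=1$. We first take $K$ large and then $k_0$ large. On bounded sets we then have $f(x,t)=-x^2/(2t)+o(1)$, and (L) applies to all the pairs used below. Set
$$\sigma=K^{-1},\quad\varrho=K^{-6},\quad m_1=K^{21/10},\quad m_2=K^{11/5},\quad B=K^{1/100}.$$
Horizontal positions are rounded to the lattice.

**Step 1: a block where the wall matters.** Divide $[2,3]$ into $K$ blocks of length $\sigma$. For a block $I=[s,s+\sigma]$, let $\zeta(I)$ be the minimum of $G(p,q)-D(p,q)$. Here $p$ is at time $s$, $q$ is at time $s+\sigma$, and both are within $K^{-1}$ of the wall.

Let $d=K^{-3/2}$. Connect $p$ and $q$ to column $\mathsf 1$ in time $d$, inwards for $G$ and outwards for $D$. Superadditivity and (L) give
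$$\mathbb E\zeta(I)\ge\mathbb EG_{\sigma-2d}-\mathbb ED_{\sigma+2d}-Cd^{1/3}.$$
By Proposition 5.1 and (2.5), this is at least $\theta\sigma^{1/3}/2$. Also $\|\zeta(I)\|_2\le C\sigma^{1/3}$. So the events $\{\zeta(I)\ge\theta\sigma^{1/3}/4\}$ are independent, and their probabilities are at least a constant not depending on $K$.

Let $\gamma_0$ be the geodesic for $D$ from $(\mathsf 1,2)$ to $(\mathsf 1,3)$. Apply Proposition 4.1 and Lemma 4.2 with $h=-\infty$. The expected number of blocks in which $\gamma_0$ comes within $\sigma^{2/3}$ of the wall is at most $2K^{1/4}$. Hence, with probability tending to one as $K\to\infty$, there is a block $I=[s,s+\sigma]$ such that
$$\zeta(I)\ge\tfrac\theta4K^{-1/3},\qquad \gamma_0>K^{-2/3}\ \text{ on }[s-\sigma,s].\tag{6.2}$$

**Step 2: the new environments.** Take $W$ and $p_0$ from Lemma 2.4 with $y=1$. A *box* has duration $\varrho$ and width $W\varrho^{2/3}$. To *activate* a box is to resample its weights, conditioned on the following event: some path inside it joins its two left corners and has weight at least $\varrho^{1/3}=K^{-2}$.

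For each block $I=[s,s+\sigma]$, consider three vertical stacks of boxes.

- The *first gate* consists of $m_1$ boxes with left side on column $\mathsf 1$, during $J_1=[s-m_1\varrho,s]$.
- The *second gate* consists of $m_1$ such boxes during $J_2=[s+\sigma,s+\sigma+m_1\varrho]$.
- The *competitor* consists of $m_2$ boxes with left side at position $B$, during $J_3=[s,s+m_2\varrho]\subset I$.

For $0\le j\le m_2$, let $\omega^{I,j}$ be $\omega$ with both gates and the first $j$ boxes of the competitor activated. The same resampled weights are used for all $j$. The law of $\omega^{I,j}$ is at most $p_0^{-3m_2}\mathbb P$. An activated gate contains a path of weight at least $K^{1/10}$. The fully activated competitor contains one of weight at least $K^{1/5}$.

Call the time interval of a box a *thin slab*. Say that the resampling *succeeds* if two conditions hold.

- Every thin slab has $Y\le K^\varepsilon$, both before and after activation.
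- We have $Y(S_k^+)\le C_K$ in every $\omega^{I,j}$.

There are polynomially many thin slabs in $K$. Activation changes the law of one thin slab by a density of at most $1/p_0$. By Lemma 2.5, with $C_K$ large, the probability of success tends to one as $K\to\infty$.

Let $\mathcal H_k$ be the event that a block satisfying (6.2) exists and that the conditional probability of success given $\omega$ is at least $1/2$. Then $\mathbb P(\mathcal H_k^c)\le p$ for large $K$.

From now on, assume that $\omega\in A_{k+1}\cap\mathcal H_k$, that scale $k$ is $K^\varepsilon$-regular, and that the resampling succeeds. Fix $I$ satisfying (6.2), and write $\omega^j=\omega^{I,j}$. It remains to find $j$ with $\omega^j\in A_k\setminus A_{k+1}$.

Call the pattern of $A_{k+1}$ *closed*. Call the same pattern with the wall opened during $I$ *open*. Let $\gamma$ be the closed geodesic in $\omega$, and let $G^\circ$ be its weight. It visits $(0,-1)$. By Lemma 2.7,
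$$\gamma(-\Lambda),\ \gamma(1),\ \gamma(\Lambda)\le CK^\varepsilon.\tag{6.3}$$
By Lemma 2.1(a), $\gamma\ge\gamma_0$ on $[2,3]$.

**Step 3: an estimate for all paths.** Consider a path $\pi$ between the global endpoints that is allowed by the open pattern, in one of the environments $\omega^j$. Call it *special* if it meets one of the three stacks or visits the wall during $I$. A path that is not special has weight at most $G^\circ$.

Let $\pi$ be special. Cut it at the times $s\pm\frac12$ and at the ends of $J_1,J_2,J_3$. In each stack where it meets an activated box, also cut it at the ends of all the thin slabs. We may add a bounded number of further cuts at sites off the wall. Let $x^*$ be the largest position of a cut, and let $Q$ be the deficit (2.3) over $[s-\frac12,s+\frac12]$.

The path passes within $B+1$ of the wall at a time within $2/K$ of $s$, and its lattice speed is one. So its chord over this window has lattice slope at most $0.6$.

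Replacing $\pi$ in the window by a geodesic for $D$ in $\omega$ gives a path of weight at most $G^\circ$. Bound this replacement from below by (L). Bound the pieces of $\pi$ from above by (U). Each thin slab contributes an error of at most $CK^{-2+5\varepsilon}(1+x^*)^\varepsilon$. We obtain
$$w(\pi)\le G^\circ-Q+\mu K^{6\varepsilon}(1+x^*)^\varepsilon.\tag{6.4}$$
Here $\mu=1$ if $\pi$ meets no activated box. We take $\mu=K^{1/10}$ if it meets activated boxes only in the gates, and $\mu=K^{1/5}$ otherwise.

Include a cut at a site where $\pi$ is within $B+1$ of the wall, at a time within $2/K$ of $s$. Then (2.3) gives $Q\ge c(x^*)^2$ whenever $x^*\ge400B$.

Suppose now that $\pi$ is special and $w(\pi)\ge G^\circ$. Then (6.4) gives $x^*\le K^{1/8}$ and $Q\le K^{1/4}$. Any two sites off the wall can be used as cuts. So, by (2.3), in the window the path moves by at most $K^{1/7}\sqrt u$ in time $u$. This has three consequences.

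- **(a)** If $\pi$ meets the competitor, it meets no gate and does not visit the wall during $I$.
- **(b)** If $\pi$ meets a gate, it is within $K^{-1}$ of the wall at both ends of that gate.
- **(c)** If $\pi$ meets the competitor, then $B/2\le\pi(s-\sigma)\le K^{1/8}$.

**Step 4: the gates.** Let $\Phi$ and $\Psi$ be the closed and open passage times in $\omega^0$. Redirect $\gamma$ between times $1$ and $\Lambda$ through both gates. By (6.3), (U) and (L), the connections cost at most $K^{3\varepsilon}$. Together with (6.4) this gives
$$G^\circ+K^{1/10}\le\Phi\le G^\circ+K^{1/10+7\varepsilon}.\tag{6.5}$$

We claim that the geodesics for $\Phi$ and $\Psi$ meet both gates. By (6.4) and (6.5), each meets at least one.

Suppose that one of them meets the second gate but not the first. Let $x\le K^{1/8}$ be its position at time $s-\frac12$, and let $z\le K^{-1}$ be its position at time $s+\sigma$. Between these times, redirect it through the first gate. The sum of the values of $f$ falls by at most
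$$C(x^2\sigma+xz+z^2/\sigma)+o(1)\le1 .$$
The errors in (U) and (L) total at most $K^{3\varepsilon}$, and the gate contributes $K^{1/10}$. This contradicts optimality. The other case is symmetric.

By (b), the geodesic for $\Phi$ is within $K^{-1}$ of the wall at both ends of $I$. The weights in $I$ are unchanged in $\omega^0$. Therefore (6.2) gives
$$\Psi\ge\Phi+\tfrac\theta4K^{-1/3}.\tag{6.6}$$
By (a), neither of the two geodesics meets the competitor.

**Step 5: the competitor.** Let $\Phi_j$ be the closed passage time in $\omega^j$. In $\omega^{m_2}$, redirect $\gamma$ through the competitor, crossing $J_1$ and $J_2$ at position $B$. By (L), including its versions for the thin slabs,
$$\Phi_{m_2}\ge G^\circ+K^{1/5}-CB^2-K^{1/10+7\varepsilon}>\Phi .$$
Let $j\ge1$ be the least index with $\Phi_j>\Phi$, and let $\pi$ be the geodesic for $\Phi_j$. It meets an activated box of the competitor, so it stays within $K^{1/8}$ of the wall in the window.

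In the $j$th thin slab of the competitor, replace $\pi$ by a geodesic for $D$ in $\omega^{j-1}$. By (U) and (L) for that slab, the loss is at most $K^{-2+7\varepsilon}$. Hence, by (6.6),
$$\Phi<\Phi_j\le\Phi_{j-1}+K^{-1}\le\Phi+K^{-1}<\Psi.\tag{6.7}$$

**Step 6: $\omega^j\in A_k$.** The geodesic for $\Psi$ avoids the competitor, so it still has weight $\Psi$ in $\omega^j$. By (6.7), the open geodesic in $\omega^j$ must visit the wall during $I$. By (a) it avoids the competitor. It is therefore the geodesic for $\Psi$.

This path meets the first gate. By (b) and (6.2), it lies to the left of $\gamma$ at time $s-m_1\varrho$. Before that time no weight has been changed, and the two patterns agree. By Lemma 2.1(a), it lies weakly to the left of $\gamma$ up to that time. So it visits $(0,-1)$.

The pattern of $A_k$ contains the open pattern. Lemma 2.1(a) now gives $\omega^j\in A_k$.

**Step 7: $\omega^j\notin A_{k+1}$.** Let $z=\pi(s-\sigma)$, so that $B/2\le z\le K^{1/8}$ by (c). Up to time $s-\sigma$, the path $\pi$ is a closed geodesic in $\omega$. Suppose that it visits $(\mathsf 1,0)$. Then it agrees with $\gamma$ at negative times, and $\pi(-\Lambda)\le CK^\varepsilon$ by (6.3).

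Cut $\pi$ at the ends of all the slabs $S_i^\pm$ between times $-\Lambda$ and $s-\sigma$. Regularity gives $Y_i\le K^\varepsilon2^{k-i}$ for $i\le k$. On either side of time $0$, the errors in (U) therefore form a geometric series. Their sum is at most $CK^\varepsilon(1+x^*)^\varepsilon$, where $x^*$ is the largest position of a cut on that side.

On the negative side, the values of $f$ sum to at most $-c(x^*)^2+o(1)$. On the positive side they sum to at most $-(x^*)^2/6+o(1)$, and $x^*\ge z$. Since $z\ge K^{1/100}/2$, the weight of $\pi$ between times $-\Lambda$ and $s-\sigma$ is at most
$$CK^{2\varepsilon}-z^2/7 .$$

Compare this with the path that goes from $(\pi(-\Lambda),-\Lambda)$ to $(z,-1)$ and then crosses every slab from position $z$ to position $z$. By (L), its weight over the same times is at least
$$-\frac{z^2}{\Lambda-1}-CK^\varepsilon(1+z)^\varepsilon .$$
This is larger, which is a contradiction. So $\pi$ does not visit $(0,-1)$, and $\omega^j\notin A_{k+1}$. ∎

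## 7. Proofs of the main theorems

Since $F(h_0-1)>0$, we have $h_c+1\le h_0$. **Theorem C** is then Proposition 3.2.

**Theorem B.** By continuity $F(h_c)=0$, so $\xi(h_c)=\infty$. Part 1 follows from Lemma 2.5 and Proposition 3.2. Part 3 follows from Propositions 3.3 and 6.1.

The inequality in part 2 is Proposition 5.1. The statements on domination and on the mean follow from $G_n\ge D_n$ and uniform integrability. A limit law has positive variance. Its lower tail is bounded by the GSE lower tail, which is $O(e^{-cs^3})$. So it is not Gaussian. ∎

**Theorem A.** Finiteness of $h_c$ is in Proposition 5.1. Let $\delta=h-h_c\in(0,1]$. The function $\xi$ is nonincreasing, and
$$\mathbb EG_n(h)-\mathbb EG_n(h_c)=\int_{h_c}^h\mathbb EN_n(h')\,dh',\qquad -Cn^{1/3}\le\mathbb EG_n(h_c)\le0 .$$

Take $n=\xi(h)$. Proposition 3.3 gives $n^{1/3}\le C\delta n^{5/6}$, so $\xi\ge c\delta^{-2}$.

Next take $n=\xi(h)-2$. If $n\ge n_1$, Proposition 6.1 gives
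$$n^{1/3}>\delta n^{1/3+a}-Cn^{1/3}.$$
In all cases $\xi\le C\delta^{-1/a}$. Since $F\asymp\xi^{-2/3}$, the theorem holds with $\beta=2/(3a)$. ∎
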